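\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\V{{\mathbb V}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cW{{\mathcal W}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Aut{\operatorname{Aut}}
\def\End{\operatorname{End}}
\def\Sym{\operatorname{Sym}}

\begin{document}

\title[Local systems on ample curves]{Finite monodromy orbits and
local systems on ample curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

\subsection{Statement of results}

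In \cite{LL1}, Landesman and Litt determine the representations of
small rank of a surface group that have finite orbit under the mapping
class group. They prove the

\begin{thm}\label{LLth}
Let $C$ be a curve of genus $g$ and let $r<\sqrt{g+1}$. If the
conjugacy class of $\rho:\pi_1(C)\to\GL_r(\C)$ has finite orbit under
the mapping class group, then $\rho$ has finite image.
\end{thm}

The same question can be asked for any smooth projective family, with
the monodromy group of the family in place of the mapping class group.
It is one of the themes of the survey \cite{Litt}. Here we answer it,
for semisimple representations, for the families of Lefschetz theory:
sufficiently ample linear systems on an arbitrary surface.

Let $B$ be a smooth connected complex projective surface and $A$ a
very ample line bundle on $B$. Let $P\subset|A^d|$ be the open set of
smooth curves, and let $C\in P$. The group $\pi_1(P)$ acts on
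$\pi_1(C)$ by outer automorphisms, and so it acts on the conjugacy
classes of representations of $\pi_1(C)$. We call the orbits
\emph{monodromy orbits}.

The conclusion of Theorem~\ref{LLth} has to be changed in this
setting, since any representation restricted from $B$ is fixed by
$\pi_1(P)$. The abelian case suggests how. Lefschetz theory says that a
class in $H^1(C,\C)$ has finite orbit exactly when it kills the
vanishing cycles. We therefore make the

\begin{defn}
The \textbf{vanishing subgroup} $K\subset\pi_1(C)$ is the kernel of
the surjection $\pi_1(C)\to\pi_1(B)$.
\end{defn}

We will prove

\begin{thm}\label{mainth}
For every $r$ there is an integer $d_0$, depending only on $r$ and the
degree $A^2$, with the following property. If $d\ge d_0$ and
$C\in|A^d|$ is smooth, then a semisimple representation
$$
\rho:\pi_1(C)\to\GL_r(\C)
$$
has finite monodromy orbit if and only if $\rho(K)$ is finite.
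\end{thm}

Thus a representation of bounded rank with finite orbit comes from $B$
as soon as we divide its image by a finite normal subgroup. In
particular, a homomorphism with Zariski dense image in a given
semisimple group of adjoint type has finite orbit only if it factors
through $\pi_1(B)$.

In \cite[\S12]{S2}, Simpson introduced the non-abelian
Noether--Lefschetz locus of a family, which records the integral
variations of Hodge structure on its fibers. In Section~\ref{vhs} we
deduce from Theorem~\ref{mainth} the corresponding Noether--Lefschetz
theorem.

\begin{cor}\label{NLcor}
Let $d\ge d_0$ and let $C\in|A^d|$ be analytically very general.
\begin{enumerate}
\item If a complex local system of rank at most $r$ on $C$ is a direct
summand of a polarizable integral variation of Hodge structure (of any
rank), then $K$ acts on it through a finite group.
\item Every polarized integral variation of Hodge structure on $C$ of
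rank at most $r$ with torsion-free monodromy group extends to $B$.
\end{enumerate}
\end{cor}

For a very general curve of genus $g$, the analogue of the corollary
is proved in \cite{LL2}. When the monodromy group of $|A^d|$ has finite
index in the mapping class group, Theorem~\ref{mainth} follows from
Theorem~\ref{LLth}. Finite index is known for many linear systems on
toric surfaces, by Salter \cite{Sa}, and on simply connected surfaces,
by Banerjee and Salter \cite{BS}. It fails as soon as $b_1(B)>0$ and
$d$ is large. The opposite end of the dynamics, the existence of
Zariski dense orbits for Lefschetz pencils, is studied by Katzarkov,
Pantev and Simpson \cite{KPS} and by Banerjee \cite{Ba}.

Our proof uses no description of the monodromy group. We show that a
pluriharmonic map of bounded rank on the universal curve, restricted to
a suitable linear subsystem, depends only on the point of $B$. The
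linear algebra behind this is in the tradition of Green's
infinitesimal proof of the Noether--Lefschetz theorem \cite{Gr}, and
the negativity it needs is that of kernels of Higgs fields (cf.
\cite{Zuo}). The last step, from unitarity to rigidity to integrality,
follows the plan of \cite{LL1}.

\section{Negative bundles and the universal curve}\label{linear}

Write $V=H^0(B,A)$ and $\delta=A^2$. In this section and the next we
fix an integer $m\ge1$, put
$$
c=m(8m^2\delta+1),\qquad z=c^2\delta,
$$
and assume that
\begin{equation}\label{bound}
d\ \ge\ 3z+2.
\end{equation}
Since $A$ is very ample, every subscheme of $B$ of length at most $d+1$
imposes independent conditions on $|A^d|$. In particular $\dim P\ge d$.
Adjunction for a hyperplane section gives $\omega_B\cdot A\ge-3\delta$,
so a curve $C\in P$ has genus at least $d^2\delta/4$. For a sheaf $F$
on $C$ we write $F(k)=F\otimes A^k$.

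Let $\cC\subset P\times B$ be the universal curve and $ev:\cC\to B$ the
projection. For $C\in P$ let $N\cong\cO_C(d)$ be the normal bundle, and
let $W\subset H^0(C,N)$ be the tangent space to $P$ at $C$. It contains
the image of $\Sym^dV$. We have
$$
T_{\cC}|_C=\{(s,v)\in (W\otimes\cO_C)\oplus T_B|_C\ :\ s\text{ and }v
\text{ have the same image in }N\}.
$$
Thus $0\to T_C\to T_\cC|_C\to W\otimes\cO_C\to0$ is the pullback of the
normal bundle sequence. For an effective divisor $Z$ on $C$, we let
$W(-Z)\subset W$ be the space of sections vanishing on $Z$. If
$\deg Z\le z$, it has codimension $\deg Z$ and generates $N(-Z)$.

\begin{defn}
A vector bundle $T$ on $C$ is \textbf{weakly negative} if it has no
subsheaf of positive degree and $H^0(C,T)=0$.
\end{defn}

We will study maps from $T_\cC|_C$ to weakly negative bundles of rank
at most $m$. The first thing we need is a bound that does not involve
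$d$.

\begin{lm}\label{sectionlm}
If $T$ has rank at most $m$ and no subsheaf of positive degree, then
$h^0(T(1))\le c$.
\end{lm}

\begin{proof}
We first check that a line bundle of degree at most $md\delta$ on $C$
has at most $8m^2\delta+1$ independent sections. Suppose it has $k+1$,
with $k>8m^2\delta$. They map $C$ with some degree $a$ onto a
nondegenerate curve $D\subset\P^k$ of degree $e$, and $ae\le md\delta$.
By Castelnuovo's bound, the geometric genus $\gamma$ of $D$ is at most
$e^2/(2k-2)$. Hence $a\gamma\le d^2\delta/16$.

By the primitive element theorem, $\C(C)$ is generated over $\C(D)$ by
a ratio of two elements of $V$. This function has degree at most
$d\delta$. The Castelnuovo--Severi inequality now gives
$$
d^2\delta/4\ \le\ g(C)\ \le\ a\gamma+ad\delta
$$
(see \cite{ACGH} for both inequalities). So $a\ge d/8$, and therefore
$e\le8m\delta<k$. This is impossible for a nondegenerate curve in
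$\P^k$.

We now prove $h^0(T(1))\le n(8m^2\delta+1)$ by induction on the rank
$n$ of $T$. If the sections of $T(1)$ lie in a proper subbundle, we
replace $T(1)$ by that subbundle. Otherwise we choose generically
independent sections $t_1,\dots,t_{n-1}$. The map
$t\mapsto t_1\wedge\dots\wedge t_{n-1}\wedge t$ sends $H^0(T(1))$ to the
sections of a line bundle of degree at most $md\delta$. Its kernel is
the space of sections of a subbundle of rank $n-1$, to which the
induction hypothesis applies.
\end{proof}

\begin{prop}\label{extendprop}
Let $T$ be weakly negative of rank at most $m$, and let
$\phi:T_\cC|_C\to T$ be a homomorphism. There is an effective divisor
$Z$ on $C$, of degree at most $z$, such that $\phi|_{T_C}$ extends to
the preimage of $N(-Z)$ in $T_B|_C$.
\end{prop}

\begin{proof}
Let $e\in\operatorname{Ext}^1(N,T)=H^1(T(-d))$ be the pushout of the
normal bundle sequence along $\phi|_{T_C}$. We must find $Z$ such that
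$e$ maps to zero in $H^1(T(-d)\otimes\cO(Z))$.

Since $\phi|_{T_C}$ extends to $T_\cC|_C$, we have $se=0$ in $H^1(T)$
for all $s\in W$. Put $F=T^\vee\otimes\omega_C$ and consider the graded
$\Sym V$-module
$$
R=\bigoplus_{k\ge1}R_k,\qquad R_k=H^0(F(k))\,/\,\Sym^kV\cdot H^0(F).
$$
By Serre duality, $e$ is a linear functional on $H^0(F(d))$ which
factors through $R_d$.

If $a,b\in V$ have no common zero on $C$, we have the Koszul sequence
$$
0\to F(k-2)\to F(k-1)^{\oplus2}\xrightarrow{(a,b)}F(k)\to0.
$$
The group $H^1(F(k-2))$ is dual to $H^0(T(2-k))$. It has dimension at
most $c$ for $k=1$, by Lemma~\ref{sectionlm}, and it vanishes for
$k\ge2$. Therefore
\begin{equation}\label{generate}
n:=\dim R_1\le c,\qquad R_k=aR_{k-1}+bR_{k-1}\quad\text{for }k\ge2.
\end{equation}
If $n=0$ then $e=0$ and we take $Z=0$. So assume $n>0$.

Let $y$ be a point of $B\setminus C$. The elements of $V$ vanishing at
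$y$ have no common zero on $C$, so we can choose $a$ and $b$ among them.
Choose $v\in V$ with $v(y)\ne0$. By \eqref{generate},
$vR_1\subset aR_1+bR_1$. Thus there are constant $n\times n$ matrices
$\alpha$ and $\beta$ such that $vI-a\alpha-b\beta$ kills the column
vector formed by a basis of $R_1$. The determinant of this matrix is a
form of degree $n$ which annihilates $R$ and does not vanish at $y$.

The forms of degree $n$ annihilating $R$ therefore define a linear
system on $B$ whose base locus is contained in $C$. As $C$ is
irreducible and $n<d$, the base locus is finite. Two general such forms
$h,h'$ cut out a subscheme of $B$ of length $n^2\delta\le z$. Let $Z$ be
its intersection with $C$.

Since $hR_{d-n}=h'R_{d-n}=0$, Serre duality gives $he=h'e=0$ in
$H^1(T(n-d))$. Now tensor the exact sequence
$$
0\to\cO(Z)\xrightarrow{(h,h')}\cO_C(n)^{\oplus2}\to
\cO_C(2n)\otimes\cO(-Z)\to0
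$$
with $T(-d)$. The last term becomes a subsheaf of $T$, because
$2n\le d$, so it has no sections. The first map is then injective on
$H^1$, and the image of $e$ in $H^1(T(-d)\otimes\cO(Z))$ is zero.
\end{proof}

For $Z$ effective of degree at most $z$, let $M_Z$ be the kernel of the
surjection $W(-Z)\otimes\cO_C\to N(-Z)$. It is a subbundle of
$T_\cC|_C$ by $s\mapsto(s,0)$. Its fiber at a point $x\notin Z$ consists
of the first order deformations of $C$ that keep $Z$ and $x$ fixed. We
say $Z$ is \emph{admissible} for $\phi$ if $\phi(M_Z)=0$.

\begin{lm}\label{lambdalm}
Let $\phi$ be as in Proposition~\ref{extendprop}. There are an
effective divisor $Z_\phi$ of degree at most $z$, and a $\C$-linear map
$\lambda$ from $W$ to the sections of $T$ over $C\setminus Z_\phi$, such
that:
\begin{enumerate}
\item $\ker\lambda=W(-Z_\phi)$;
\item if $x\notin Z_\phi$ and $s(x)=0$, then $\lambda(s)(x)=\phi_x(s,0)$;
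\item an effective divisor $Z$ of degree at most $z$ is admissible if
and only if $Z\ge Z_\phi$.
\end{enumerate}
\end{lm}

\begin{proof}
Regard the extension given by Proposition~\ref{extendprop} as a
rational homomorphism $\psi$ from $T_B|_C$ to $T$. It is regular on
$T_C$. Let the multiplicity of $Z_\phi$ at $x$ be the order of the pole
of $\psi(\nu)$, for $\nu$ a local section of $T_B|_C$ transverse to $C$
at $x$. Then $\deg Z_\phi\le z$. For $s\in W$ put
$$
\lambda(s)=\phi(s,v)-\psi(v),
$$
where $v$ is any local lift of $s$ to $T_B|_C$. This does not depend on
$v$. It is regular on all of $C$ if and only if $s\in W(-Z_\phi)$, and
in that case it is zero because $H^0(T)=0$. This proves (1). For (2),
choose the lift with $v(x)=0$.

By (1) and (2), any $Z\ge Z_\phi$ is admissible. Conversely, let $Z$ be
admissible and let $s\in W(-Z)$. Choose a nonzero
$s_0\in W(-Z-Z_\phi)$. For general $x$, the section
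$s-(s(x)/s_0(x))s_0$ lies in the fiber of $M_Z$ at $x$, so
$\lambda(s)(x)=0$. Hence $W(-Z)\subset W(-Z_\phi)$. Since $W(-Z)$
generates $N(-Z)$, we get $Z\ge Z_\phi$.
\end{proof}

\section{A fixed point theorem}\label{fixed}

Let $P'\to P$ be a connected finite \'etale cover, let $\cC'\to P'$ be
the pullback of the universal curve, and let $\Gamma=\pi_1(\cC')$. The
fibers have genus at least two, so there is an exact sequence
$$
1\to\pi_1(C)\to\Gamma\to\pi_1(P')\to1.
$$
The vanishing subgroup $K$ is the intersection of $\pi_1(C)$ with the
kernel of $ev_*:\Gamma\to\pi_1(B)$. It is therefore normal in $\Gamma$,
and it does not depend on the choice of fiber.

\begin{defn}\label{negdef}
Let $\Gamma$ act on a real manifold $X$, and let $f$ be a smooth
equivariant map from the universal cover of $\cC'$ to $X$. We say $f$
is \textbf{$m$-negative} if there are a holomorphic vector bundle $E$ on
$\cC'$ and a holomorphic homomorphism $\theta:T_{\cC'}\to E$ such that:
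\begin{enumerate}
\item a tangent vector of type $(1,0)$ is killed by $\theta$ if and
only if it is killed by the complexified differential of $f$, and
\item for every fiber $C$, the image of $T_{\cC'}|_C\to E|_C$ is weakly
negative of rank at most $m$.
\end{enumerate}
\end{defn}

\begin{thm}\label{fixedth}
If there is an $m$-negative map to $X$, then $K$ fixes a point of $X$.
\end{thm}

For $C\in P'$, write $Z_C$ and $\lambda_C$ for the data that
Lemma~\ref{lambdalm} attaches to the restriction of $\theta$. To first
order, $f$ does not change when $C$ moves with $Z_C$ and one more point
held fixed. The difficulty is that $Z_C$ itself moves with $C$. The next
two lemmas deal with this. We identify small open subsets of $P'$ with
their images in $P$.

\begin{lm}\label{integrablelm}
There is a nonempty open set $O\subset P'$ on which
$Z_C=\sum m_ip_i(C)$, with constant multiplicities $m_i$ and disjoint
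holomorphic sections $p_i$. The spaces $W(-Z_C)$ form an integrable
holomorphic subbundle $\cW\subset T_O$.
\end{lm}

\begin{proof}
For $k\le z$, consider the $k$th relative symmetric power of
$\cC'\to P'$. The bundles $M_Z$ vary holomorphically over it, so the
admissible divisors form a closed analytic subset $\Sigma_k$. The image
of $\Sigma_k$ in $P'$ is closed and analytic, and by
Lemma~\ref{lambdalm}(3) it is the set where $\deg Z_C\le k$. Take the
least $k$ for which this is all of $P'$. Over a dense open set, the
fiber of $\Sigma_k$ is the single point $Z_C$. On a smaller open set
$O$, the divisor $Z_C$ therefore varies holomorphically and with
constant multiplicities.

Now fix $C\in O$, and let $\xi_1,\xi_2$ be holomorphic sections of $\cW$
near $C$. For a third section $\xi_0$, the classes of $[\xi_0,\xi_1]$
and $[\xi_0,\xi_2]$ in $W/W(-Z_C)$ depend only on $\xi_0(C)$, and do so
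linearly. Since $\dim W>3z$, we can choose $\xi_0$ such that both
classes vanish and $\xi_0(C)\neq0$.

Let $x\in C$ be a point where the section $\xi_0(C)$ of $N$ does not
vanish. In particular $x\notin Z_C$. Let $q$ be a local equation of
$\cC$ in $O\times B$ near $(C,x)$. Regard the $\xi_i$ as vector fields on
$O\times B$, and put
$$
\eta_i=\xi_i-a_i\xi_0,\qquad a_i=\xi_i(q)/\xi_0(q)\qquad(i=1,2).
$$
These fields are tangent to $\cC$ and to the fibers of $ev$. Along each
nearby curve $C'$ they are sections of $M_{Z_{C'}}$, so they are killed
by $\theta$. By Definition~\ref{negdef}(1) they annihilate $f$. Then so
does their bracket, which is therefore killed by $\theta$ too. But
$$
[\eta_1,\eta_2]=[\xi_1,\xi_2]-a_2[\xi_1,\xi_0]-a_1[\xi_0,\xi_2]
+(\text{a multiple of }\xi_0).
$$
Its value at $(C,x)$ is thus a vector $(s,0)$ with
$s\equiv[\xi_1,\xi_2](C)$ modulo $W(-Z_C)$. By Lemma~\ref{lambdalm}(1)
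and (2), $\lambda_C([\xi_1,\xi_2](C))$ vanishes at $x$. This holds for
all but finitely many $x$, so
$[\xi_1,\xi_2](C)\in\ker\lambda_C=W(-Z_C)$.
\end{proof}

A leaf of $\cW$ need not be algebraic. For example, it might consist of
the curves tangent to a fixed analytic arc. The curves tangent to that
arc at a fixed point do form a linear system, however, and the same
thing happens in general.

\begin{lm}\label{linearlm}
There are a curve $C_0\in O$ and a subscheme $Y\subset C_0$ of length at
most $2z$ with the following property. If $\Lambda\subset|A^d|$ is the
linear system of curves containing $Y$, then a neighborhood of $C_0$ in
$\Lambda$ lies in a leaf of $\cW$.
\end{lm}

\begin{proof}
Let $\cL$ be a small connected piece of a leaf. It has codimension
$\sum m_i$ in $P$. Near the $i$th point choose coordinates $(u,w)$ on
$B$ in which the curves of $\cL$ are graphs $w=g_C(u)$. Let $u_i(C)$ be
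the $u$-coordinate of $p_i(C)$, and put
$j_{i,l}(C)=g_C^{(l)}(u_i(C))$. The derivative of $g_C$ along a tangent
vector of $\cL$ vanishes to order $m_i$ at $u_i(C)$. So on $\cL$ we have
\begin{equation}\label{contact}
dj_{i,l}=j_{i,l+1}\,du_i\qquad(0\le l<m_i).
\end{equation}

Let $I$ be the set of indices for which $u_i$ is not constant on $\cL$,
and choose $C_0\in\cL$ with $du_i\ne0$ at $C_0$ for all $i\in I$. If
$i\notin I$, then \eqref{contact} shows that
$j_{i,0},\dots,j_{i,m_i-1}$ are constant. If $i\in I$, it shows that
near $C_0$ they are functions of $u_i$ alone. In that case $j_{i,m_i}$,
being the derivative of the last of these functions, is a function of
$u_i$ as well.

Put $Y=Z_{C_0}+\sum_{i\in I}p_i(C_0)$. Let $\cL'\subset\cL$ be the
analytic germ at $C_0$ defined by $u_i=u_i(C_0)$ for $i\in I$. We have
just seen that $\cL'\subset\Lambda$. The codimension of $\cL'$ in $P$ is
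at most $\sum m_i+|I|$. This is the length of $Y$, and so it is the
codimension of $\Lambda$. Hence $\cL'$ is the germ of $\Lambda$ at
$C_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixedth}]
Take $\Lambda$ as in Lemma~\ref{linearlm}. Let $\cC_\Lambda$ be the
universal curve over $\Lambda\cap P$, and let $\cD\subset\cC_\Lambda$ be
the preimage of $B\setminus Y$. For $x\in B\setminus Y$, the members of
$\Lambda$ through $x$ form a hyperplane. By \eqref{bound}, distinct
points give distinct hyperplanes. Only finitely many hyperplanes lie in
the proper closed subset $\Lambda\setminus P$. Thus $ev:\cD\to B$ is
smooth, and outside a finite subset of $B$ its fibers $\cD_x$ are
nonempty and irreducible. For such a morphism, Nori's lemma
\cite[Lemma 1.5]{Nori} says that
$$
\pi_1(\cD_x)\to\pi_1(\cD)\to\pi_1(B)\to1
$$
is exact for general $x$. Fix a base point $(C,x)$ in such a fiber. Since
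$\pi_1(\cD)\to\pi_1(\cC_\Lambda)$ is surjective, every loop
$\gamma\in K\subset\pi_1(C,x)$ is homotopic in $\cC_\Lambda$ to a loop
$\gamma'$ in $\cD_x$.

Let $\Lambda'$ be the component of the preimage of $\Lambda\cap P$ in
$P'$ that contains $C_0$. Let $\cD'\subset\cC'$ be the preimage of $\cD$
over $\Lambda'$. It is a connected complex manifold. By
Lemma~\ref{linearlm}, $\theta$ kills the tangent spaces to the fibers of
$ev:\cD'\to B$ on a nonempty open subset of $\cD'$. By the identity
theorem it kills them everywhere.

Lift the base point to $\cD'$. The loop $\gamma$ lifts to a loop in
$\cC'$, and hence so does $\gamma'$. The lift of $\gamma'$ represents
$\gamma$ in $\Gamma$ and lies in a fiber of $ev:\cD'\to B$. By
Definition~\ref{negdef}(1), $f$ is constant along its lift to the
universal cover. So every $\gamma\in K$ fixes the value of $f$ at the
base point.
\end{proof}

We will use the theorem twice, once with $X$ a symmetric space and once
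with $X$ an affine space.

\begin{cor}\label{boundedcor}
Let $\tau:\Gamma\to\GL_n(\C)$ be a representation with $n^2\le m$ and
$|\det\tau|=1$, whose restriction to $\pi_1(C)$ is irreducible. Then
$\tau(K)$ has compact closure.
\end{cor}

\begin{proof}
A semisimple local system on a smooth quasi-projective variety carries a
pluriharmonic metric, by work of Corlette, Jost--Zuo and Mochizuki (see
\cite{Mo}). Choose one for $\tau$, and divide it by the $n$th root of its
determinant. It is still pluriharmonic, and it is now an equivariant map
$f$ to the space $X$ of positive Hermitian forms of determinant one. Let
$(E_0,\theta)$ be the associated Higgs bundle. Then
$\theta:T_{\cC'}\to\End E_0$ is holomorphic and traceless, and up to a
constant it is the $(1,0)$ part of $df$.

The equation $\theta\wedge\theta=0$ says that the values of $\theta$ at
any point commute. So the image $T$ of $T_{\cC'}|_C$ is killed by the
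Higgs field of $\End E_0|_C$, and every subsheaf of $T$ is a Higgs
subsheaf. On the compact curve $C$, a harmonic bundle is polystable of
degree zero, and its Higgs endomorphisms are its flat endomorphisms
\cite[\S1]{S1}. It follows that $T$ has no subsheaf of positive degree,
and that a section of $T$ is a traceless scalar. Thus $f$ is
$m$-negative, and $K$ fixes a positive Hermitian form.
\end{proof}

\begin{cor}\label{cocyclecor}
Let $U$ be a unitary representation of $\Gamma$ of dimension at most
$m$. Every $\Gamma$-invariant class in $H^1(\pi_1(C),U)$ restricts to
zero in $H^1(K,U)$.
\end{cor}

\begin{proof}
The subspace of $\pi_1(C)$-invariants of $U$ is a direct summand, so it
is enough to treat two cases.

Suppose first that $\pi_1(C)$ acts trivially. The class is then a
$\pi_1(P')$-equivariant homomorphism $b:H_1(C,\Z)\to U$. The kernel of
$H_1(C,\Z)\to H_1(B,\Z)$ is generated by the vanishing cycles
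$\epsilon$ of a Lefschetz pencil, and the transvections
$y\mapsto y\pm\langle y,\epsilon\rangle\epsilon$ are monodromy
transformations \cite[Chapters 2 and 3]{Vo}. A power of each
transvection comes from $\pi_1(P')$. Since orbits in $U$ are bounded, we
get $\langle y,\epsilon\rangle b(\epsilon)=0$ for all $y$. Hence
$b(\epsilon)=0$, and $b$ vanishes on $K$.

Suppose now that $\pi_1(C)$ has no invariants in $U$. The groups
$H^1(C,U)$ form a polarized complex variation of Hodge structure of
weight one on $P'$, and our class is a flat section. By the theorem of
the fixed part (\cite{Sch}, \cite[\S1]{De}), its Hodge components are
flat. Treating them separately, and replacing $U$ by its complex
conjugate for the second, we may assume that the class has type $(1,0)$
on every fiber. It is then given by a holomorphic family of $U$-valued
holomorphic one-forms $\alpha_C$.

By the Hochschild--Serre sequence the class extends to $\Gamma$. A
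cocycle $b$ representing the extension makes $\Gamma$ act on $X=U$ by
affine maps. On the universal cover of each fiber, $\alpha_C$ has
exactly one primitive that is equivariant for $\pi_1(C)$. By uniqueness
these primitives define a $\Gamma$-equivariant map $f$ on the universal
cover of $\cC'$.

The map $f$ is holomorphic. Indeed, the primitives that vanish along a
local holomorphic section of $\cC'\to P'$ vary holomorphically. Their
period cocycles differ from $b$ by coboundaries, and the vector giving a
coboundary is a linear function of that coboundary.

Now take $E$ to be the flat bundle attached to $U$, and $\theta=df$. The
bundle $E|_C$ is unitary, so it is semistable of degree zero and its
holomorphic sections are flat. Hence its subsheaves are weakly negative,
and $f$ is $m$-negative. By Theorem~\ref{fixedth}, $K$ has a fixed point
in $X$. That is, $b|_K$ is a coboundary.
\end{proof}

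\section{Proof of the main theorem}

We begin with the easy direction, which needs no bound on the rank.

\begin{prop}\label{easyprop}
If $\rho(K)$ is finite, then $\rho$ has finite monodromy orbit.
\end{prop}

\begin{proof}
Write $\pi=\pi_1(C)$ and $K_0=K\cap\ker\rho$. Since $\pi_1(B)$ is
finitely presented, $K$ is the normal closure in $\pi$ of a finite set.
A $\pi$-equivariant homomorphism from $K$ to a finite group $Q$ is
determined by the action $\pi\to\Aut Q$ and the images of this set. So
only finitely many normal subgroups of $\pi$ are contained in $K$ with a
given index, and a subgroup of finite index in $\pi_1(\cC)$ normalizes
$K_0$.

After multiplying an element of that subgroup by an element of $\pi$, we
may assume that it maps to $1$ in $\pi_1(B)$. It then acts on $\pi/K_0$
by an automorphism inducing the identity on $\pi/K$. There are only
finitely many such automorphisms, because each generator has only
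finitely many possible images.
\end{proof}

For the other direction we need two results about a smooth connected
quasi-projective variety $S$.

\begin{itemize}
\item (Esnault--Kerz \cite{EK}.) The representations with
quasi-unipotent monodromy at infinity are Zariski dense in
$\operatorname{Hom}(\pi_1(S),\SL_n(\C))$.
\item (Esnault--Groechenig \cite[Theorem 1.1]{EG}.) Let $\V$ be an
irreducible local system on $S$ with determinant of finite order and
quasi-unipotent monodromy at infinity. If $\V$ is cohomologically rigid,
then it is defined over the ring of integers of a number field.
\end{itemize}

Cohomological rigidity is the vanishing of a certain subspace of
$H^1(S,\End^0\V)$, where $\End^0$ denotes traceless endomorphisms. In
our case the whole space will vanish.

There are finitely many semisimple Lie algebras of dimension at most
$r^2$. Let $o$ be the largest order of their outer automorphism groups.
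We put $m=or^4$, and we take $d_0$ to be the right side of
\eqref{bound}.

Let $\rho$ be semisimple of rank $r$ with finite monodromy orbit. Let
$P'\to P$ be the cover given by the stabilizer of its class, and keep
the notation of Section~\ref{fixed}. The Zariski closure $H$ of the
image of $\rho$ is reductive. For each $\gamma\in\Gamma$ there is a
matrix $g_\gamma$ with
$$
\rho(\gamma x\gamma^{-1})=g_\gamma\,\rho(x)\,g_\gamma^{-1}
\qquad\text{for all }x\in\pi_1(C).
$$
It is unique up to the centralizer of $H$. Conjugation by $g_\gamma$
therefore defines an action of $\Gamma$ on $H$, extending the action of
$\pi_1(C)$ by conjugation. Let $\fh$ be the Lie algebra of the derived
group of the identity component $H^0$.

\begin{lm}\label{adjointlm}
The vanishing subgroup acts trivially on $\fh$.
\end{lm}

\begin{proof}
The irreducible summands of $\fh$ under $\pi_1(C)$ are the sums of the
simple ideals in a single $H$-orbit. After enlarging the cover $P'$, we
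may assume that $\Gamma$ preserves each of them. Let $\fg$ be one, and
let $\tau:\Gamma\to\Aut\fg$ be the action. Let $G$ be the identity
component of $\Aut\fg$. It lies in the Zariski closure of
$\tau(\pi_1(C))$. Suppose that $\tau(K)\ne1$.

The Lie algebra of the Zariski closure of $\tau(K)$ is stable under
$\pi_1(C)$, so it is $0$ or $\fg$. If it were $0$, then $\tau(K)$ would
be a finite group normalized by the connected group $G$. It would then
centralize $G$, and so be trivial. Hence the Zariski closure of $\tau(K)$
contains $G$.

We first show that $\tau$ is unitary. Automorphisms of $\fg$ preserve
the Killing form, so they have determinant $\pm1$. By
Corollary~\ref{boundedcor}, the closure of $\tau(K)$ in the classical
topology is compact. Since its Zariski closure contains $G$, its Lie
algebra is a compact real form of $\fg$. As $K$ is normal, $\Gamma$
preserves this real form, on which the Killing form is definite. So
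$\tau$ is unitary. The same argument applies to the conjugate of $\tau$
by any automorphism of the field $\C$.

Next we show rigidity. Let $\Gamma_1=\tau^{-1}(G)$. It is normal of
index at most $o$ in $\Gamma$, and it is the fundamental group of a
finite \'etale cover $S$ of $\cC'$. Let $\fg_1$ be a simple ideal of
$\fg$, and let $\tau_1:\Gamma_1\to\SL(\fg_1)$ be the resulting
irreducible representation. Put
$$
U=\operatorname{Ind}_{\Gamma_1}^{\Gamma}\End^0(\fg_1).
$$
This is a unitary representation of dimension at most $m$. As a
representation of $\Gamma_1$, it is a sum of spaces $\End^0(\fg_i)$ with
$\fg_i$ a simple ideal of $\fg$. The image of $K\cap\Gamma_1$ is Zariski
dense in $G$, so $U^K=0$ by Schur's lemma. By inflation and restriction,
$H^1(\Gamma,U)\to H^1(K,U)$ is injective. By Corollary~\ref{cocyclecor}
it is zero. Shapiro's lemma now gives
$$
H^1(S,\End^0\fg_1)=H^1(\Gamma,U)=0.
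$$

It follows that the conjugacy class of $\tau_1$ is open in
$\operatorname{Hom}(\Gamma_1,\SL(\fg_1))$. By the theorem of
Esnault--Kerz, $\tau_1$ has quasi-unipotent monodromy at infinity. By
the theorem of Esnault--Groechenig, it is then conjugate to a
representation with entries in the ring of integers of a number field.
All of its Galois conjugates are unitary, so these entries are bounded
under every complex embedding, and the image of $\tau_1$ is finite. This
contradicts the Zariski density of $\tau(\Gamma_1)$ in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainth}]
It remains to deal with the center. Let $D$ be the identity component of
the center of $H^0$, a torus. By Lemma~\ref{adjointlm},
$\rho(K)\cap H^0$ is central in $H^0$. So $K_1=K\cap\rho^{-1}(D)$ has
finite index in $K$.

Let $\C^r=\bigoplus_{j\in J}E_j$ be the decomposition into weight spaces
for $D$, and let $\cN\subset\GL_r(\C)$ be the group of matrices that
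permute the $E_j$. It contains $H$ and all the $g_\gamma$. The
permutation of $J$ induced by $g_\gamma$ depends only on $\gamma$. This
makes $U=\C^J$, with its standard basis $e_j$, a unitary representation
of $\Gamma$.

Choose a generator of each line $\det E_j$. For $g\in\cN$, let
$\det_j(g)\in\C^*$ be the scalar by which $g$ maps $\det E_j$ to
$\det E_{gj}$. For any homomorphism $\ell$ from $\C^*$ to the additive
group $\C$, the formula
$$
b(g)=\sum_{j\in J}\ell({\det}_j(g))\,e_{gj}
$$
defines a cocycle on $\cN$. Inner automorphisms act trivially on
$H^1(\cN,U)$, so the class of $b\circ\rho$ in $H^1(\pi_1(C),U)$ is
invariant under $\Gamma$. By Corollary~\ref{cocyclecor}, $b\circ\rho$ is
a coboundary on $K$. It therefore vanishes on $K_1$, which acts
trivially on $U$.

Since $\ell$ was arbitrary, $\det_j(\rho(x))$ is a root of unity for
every $x\in K_1$ and every $j$. But $\rho(x)$ acts on each $E_j$ by a
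scalar, so it has finite order. By Selberg's lemma, the finitely
generated linear group $\rho(\pi_1(C))$ has a torsion-free subgroup of
finite index. Hence $\rho(K_1)$ is finite, and so is $\rho(K)$. Together
with Proposition~\ref{easyprop}, this proves the theorem.
\end{proof}

\section{Application: variations of Hodge structure}\label{vhs}

Let $\widetilde P$ be the universal cover of $P$. We say that a property
holds for an \emph{analytically very general} curve if it holds outside
the image of a countable union of proper closed analytic subsets of
$\widetilde P$.

The fundamental groups of the fibers over $\widetilde P$ are all
identified with one group $\pi$. For $\eta:\pi\to\GL_n(\Z)$, let
$\Sigma_\eta\subset\widetilde P$ be the set of points at which $\eta$
underlies a polarizable complex variation of Hodge structure. Simpson
\cite[\S12]{S2} shows that $\Sigma_\eta$ is a closed analytic subset.
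Deligne's finiteness theorem (\cite{De}, see also \cite[\S12]{S2}) says
that, for given $n$, a point of $\widetilde P$ lies in $\Sigma_\eta$ for
only finitely many $\eta$, up to conjugacy over $\C$.

\begin{proof}[Proof of Corollary~\ref{NLcor}]
There are countably many $\eta$ in all. Take $C$ outside the images of
those $\Sigma_\eta$ that are proper subsets. If $\eta$ underlies a
polarizable variation on $C$, then $\Sigma_\eta=\widetilde P$. So every
member of the monodromy orbit of $\eta$ underlies a polarizable
variation on $C$, and the orbit is finite by Deligne's theorem. The
representation $\eta\otimes\C$ is semisimple, and has finitely many
direct summands up to isomorphism. Each summand therefore has finite
orbit, and (1) follows from Theorem~\ref{mainth}.

In case (2), the group $K$ acts trivially, so the integral local system
and its polarization form extend to $B$. By \cite[\S1]{De}, the complex
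variation on $C$ is a sum $\bigoplus\V_i\otimes H_i$. Here the $H_i$ are
constant Hodge structures, and the $\V_i$ are distinct irreducible local
systems, each carrying a variation that is unique up to shift. Since
$\pi_1(C)\to\pi_1(B)$ is surjective, the extension of $\V_i$ to $B$ also
underlies a variation \cite[Corollary 4.3]{S1}. After a shift, this
restricts to the given one on $C$.

Thus the complex variation extends to $B$, and the same decomposition on
$B$ shows that it does so uniquely. By uniqueness the extension is
compatible with complex conjugation. It is polarized by the given form,
because a flat Hermitian form on $\V_i$ is unique up to a scalar.
\end{proof}

Polarized abelian schemes are the same thing as polarized integral
variations of type $(-1,0)+(0,-1)$, and principal congruence subgroups of
level at least three are torsion-free. So we have the

\begin{cor}
Given $g$, let $d$ be large and let $C\in|A^d|$ be analytically very
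general. Then every polarized abelian scheme of relative dimension $g$
over $C$, with a full level structure of level at least three, is the
restriction of an abelian scheme over $B$.
\end{cor}

\section{Further questions}

\subsection{Complete intersections}

Let $B'$ be a smooth projective variety of dimension $n\ge3$. A smooth
complete intersection surface $B\subset B'$ has the same fundamental
group. Applying Theorem~\ref{mainth} to $B$ gives the same description
of the finite orbits for complete intersection curves in $B'$, provided
that the last degree is large compared with the others. This restriction
comes from the dependence of Lemma~\ref{sectionlm} and
Proposition~\ref{extendprop} on $\delta$.

\begin{ques}
Does Theorem~\ref{mainth} hold for complete intersection curves of
multidegree $(d,\dots,d)$ in $B'$, once $d$ is large in terms of $r$?
\end{ques}

\subsection{Representations that are not semisimple}

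Theorem~\ref{LLth} makes no assumption of semisimplicity.
Corollary~\ref{cocyclecor} controls the invariant extension classes with
unitary coefficients. We have not treated extensions of non-unitary local
systems coming from $B$, nor extension classes that are invariant only
up to automorphisms.

\begin{ques}
Can the word ``semisimple'' be removed from Theorem~\ref{mainth}?
\end{ques}

\subsection{The rank}

The bound $d_0$ must depend on $r$. On any curve of genus at least two,
the Kodaira--Parshin construction gives semisimple representations with
infinite image that have finite orbit under the whole mapping class
group (see \cite{LL1}). For $B=\P^2$, the vanishing subgroup is all of
$\pi_1(C)$, so these representations violate the conclusion of the
theorem. Our $d_0$ is explicit, but we have made no effort to make it
small. Since $C$ has genus about $d^2\delta/2$, Theorem~\ref{LLth}
suggests that a bound linear in $r$ may be enough.

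\end{document}
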